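\documentclass[rmp,aps,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newenvironment{proof}{\noindent\textbf{Proof~}}{\hfill$\Box$\medskip}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\pmax}{p_{\max}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Maximally strong entropic uncertainty relations for any number of settings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The best entropic uncertainty relation that $L$ projective measurements with $k$ outcomes can obey bounds their average entropy from below by $(1-1/L)\log k$. Anti-commuting observables reach this value for $k=2$, and Wehner and Winter asked whether it can be reached with $L>2$ settings and a constant number $k>2$ of outcomes. We show that it can. For every power of two $k$ above an absolute constant, and for every $L$, there are $L$ projective measurements in finite dimension that attain the bound exactly.
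\end{abstract}

\maketitle

An entropic uncertainty relation states that no preparation makes the outcomes of several given measurements predictable at once. For two measurements the strongest such statement comes from the inequality of \citet{MU}, applied to mutually unbiased bases: the two entropies add up to at least the entropy of a uniform outcome. For more settings, unbiasedness alone may give nothing beyond this pairwise bound \cite{BW}.

To be precise, let $\cM_1,\ldots,\cM_L$ be projective measurements with $k$ outcomes each, and let $H(\cM_j|\rho)$ be the Shannon entropy of the outcome of $\cM_j$ on the state $\rho$. An eigenstate of $\cM_1$ makes one entropy vanish, so the most one can ask for is
\begin{equation}\label{eq:max}
\frac1L\sum_{j=1}^L H(\cM_j|\rho)\ \ge\ \Bigl(1-\frac1L\Bigr)\log k\qquad\text{for all }\rho .
\end{equation}
Such a relation is called \emph{maximally strong}. \citet{WW08} proved it for $k=2$ and every $L$, using the generators of a Clifford algebra. In their survey \cite{WW10} they noted that the obvious generalization of that algebra fails. As the principal open problem, they asked for measurements obeying (\ref{eq:max}) with $L>2$ and a constant $k>2$.

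Later work has dealt mostly with measurements in bases, where $k$ is the dimension, and has reached (\ref{eq:max}) up to an error term. \citet{FHS} showed that a constant number of random bases gives an average entropy close to $\log k$. \citet{ALPZ} obtained $(1-1/L)\log k-O(1)$, which settled the asymptotic question of the survey. For Haar random bases the error does not go away: for fixed $L$ it tends to $(1-1/L)(1-\gamma)$ nats, where $\gamma$ is Euler's constant \cite{ABBG}. In small dimensions, numerical minimization indicates that (\ref{eq:max}) holds for one triple of mutually unbiased bases in $\CC^5$ \cite{RMM,Serino}. We know of no earlier example with $k>2$ and $L\ge4$.

Here we solve the problem for all $L$, with a number of outcomes that does not depend on $L$. Theorem~\ref{thm:main} gives an absolute constant $n_0$ such that (\ref{eq:max}) can be achieved in finite dimension whenever $k=2^n$ with $n\ge n_0$. Equality holds only for eigenstates. As in the Clifford case, the projectors have high rank. We do not compute $n_0$, and our proof would give a very large value.

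\paragraph*{Outline.}
Section~\ref{sec:prelim} fixes notation and explains how to pass from group algebras to matrices. In Section~\ref{sec:free} we consider free measurements, which come within $O((\log k)/(kL))$ of (\ref{eq:max}) for every $k$. Section~\ref{sec:nested} contains the construction and the main theorem. We end with an application to locking and some open problems. The estimates behind the main theorem are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Entropic quantities}

Logarithms are natural, and $[r]=\{1,\ldots,r\}$. For projective measurements $\cM_j=\{P_{j,x}\}_x$ and a state $\rho$ we put $p_j(x)=\Tr(P_{j,x}\rho)$ and $\pmax=\max_{j,x}p_j(x)$. It is convenient to work with the total \emph{deficit}
\[
D=\sum_{j=1}^L\bigl(\log k-H(\cM_j|\rho)\bigr)=\sum_{j,x}p_j(x)\log\bigl(kp_j(x)\bigr).
\]
Relation (\ref{eq:max}) says that $D\le\log k$ for all states. For a real function $g$ of the outcome, $\EE g$ and $\Var g$ always refer to the uniform distribution.

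\subsection{Mutually unbiased measurements}

Suppose that (\ref{eq:max}) holds. Then every vector in the range of $P_{i,x}$ gives uniform outcomes in all other settings, that is,
\begin{equation}\label{eq:mum}
P_{i,x}P_{j,y}P_{i,x}=\frac1k\,P_{i,x}\qquad\text{for all }i\ne j\text{ and all }x,y .
\end{equation}
Measurements with this property are called \emph{mutually unbiased} \cite{Tavakoli}. \citet{FKN} showed that there are arbitrarily many of them for each $k$. Condition (\ref{eq:mum}) takes care of the states that are extremely close to an eigenstate.

\begin{lemma}\label{lem:local}
Suppose that (\ref{eq:mum}) holds and that $\eta:=1-\pmax\le e^{-16kL-1}$. Then $D\le\log k-\eta$.
\end{lemma}
\begin{proof}
By purifying, we may assume that the state is a unit vector $\psi$. Let $p_i(x)=1-\eta$. Every other outcome of $\cM_i$ has probability at most $\eta$, so $H(\cM_i|\psi)\ge\eta\log(1/\eta)$.

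For $j\ne i$ we have $\|P_{j,y}P_{i,x}\psi\|^2=(1-\eta)/k$. By the triangle inequality, the vector $\sqrt{p_j}$ is within Euclidean distance $\sqrt\eta+(1-\sqrt{1-\eta})\le2\sqrt\eta$ of the constant vector $k^{-1/2}$. Hence
\[
\log k-H(\cM_j|\psi)\le k\sum_y\bigl(p_j(y)-1/k\bigr)^2\le4k\sum_y\bigl(\sqrt{p_j(y)}-k^{-1/2}\bigr)^2\le16k\eta .
\]
Adding up gives $D\le\log k-\eta(\log(1/\eta)-16kL)$.
\end{proof}

\subsection{From group algebras to matrices}

Our measurements will first be defined in the left regular representation $\lambda$ of an infinite group $G$. To bring them to finite dimension we use a theorem of \citet[Theorem 1.1, Corollary 1.2 and the remark between them]{MT}, which extends the result of \citet{HT} for free groups. It states that if $G$ is a finitely generated Coxeter group, or a finitely generated virtually free group, then there are finite-dimensional unitary representations $\pi_N$ of $G$ with
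\begin{equation}\label{eq:strong}
\lim_{N\to\infty}\|\pi_N(z)\|=\|\lambda(z)\|\qquad\text{for all }z\in\CC[G].
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $\{P_{j,x}\}_x$, $j\in[L]$, be projective measurements in the $*$-algebra $\CC[G]\otimes M_q(\CC)$. Let $\cP$ and $\cP_N$ be the sets of tuples $(p_1,\ldots,p_L)$ given by density operators in the representations $\lambda\otimes\mathrm{id}$ and $\pi_N\otimes\mathrm{id}$. If (\ref{eq:strong}) holds, then every continuous function $\Phi$ of the tuple satisfies
\[
\limsup_{N\to\infty}\ \sup_{\cP_N}\Phi\ \le\ \sup_{\cP}\Phi .
\]
\end{lemma}
\begin{proof}
By (\ref{eq:strong}), the $\pi_N$ define an injective $*$-homomorphism from the reduced $C^*$-algebra of $G$ into the algebra of bounded sequences of matrices modulo null sequences. It remains injective, and hence isometric, after tensoring with $M_q(\CC)$. Apply this to $\sum_{j,x}a_{j,x}P_{j,x}$ with $a_{j,x}\ge0$. In any representation, the norm of this element is the supremum of $\sum a_{j,x}p_j(x)$ over states. So the claim holds for linear $\Phi$ with nonnegative coefficients, and after adding a constant it holds for all linear $\Phi$.

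The closure of $\cP$ is convex. By the separation theorem, it therefore contains every limit point of a sequence taken from the sets $\cP_N$. The claim follows by compactness.
\end{proof}

\section{Free measurements}\label{sec:free}

We begin with a simple construction that just misses (\ref{eq:max}), since it shows what the exact one has to imitate. Sorting words by their first letter, as we do below, is the standard way to bound norms in free products \cite{Haagerup,Voiculescu}.

\begin{theorem}\label{thm:free}
For all $k\ge3$ and $L\ge2$ there are $L$ projective measurements with $k$ outcomes in finite dimension such that, for all $\rho$,
\[
\frac1L\sum_{j=1}^LH(\cM_j|\rho)\ \ge\ \Bigl(1-\frac1L\Bigr)\log k-\frac{2\log k}{L(k-2)} .
\]
\end{theorem}
\begin{proof}
Let $G$ be the free product of $L$ cyclic groups of order $k$, with generators $a_j$. Let $\cM_j$ be the spectral measurement of $\lambda(a_j)$, and let $\Pi_j$ project onto the reduced words that begin with a nontrivial power of $a_j$. The $\Pi_j$ are mutually orthogonal. Write $\Pi_j^\perp=1-\Pi_j$. Each coset $\langle a_j\rangle w$ has exactly one element outside $\Pi_j$, so
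\begin{equation}\label{eq:pingpong}
\Pi_j^\perp P_{j,x}\Pi_j^\perp=\Pi_j^\perp/k .
\end{equation}
For a unit vector $\psi$ put $g_j(x)=\sqrt{kp_j(x)}$. By (\ref{eq:pingpong}), $g_j(x)$ differs from the constant $\|\Pi_j^\perp\psi\|$ by at most $\sqrt k\,\|P_{j,x}\Pi_j\psi\|$. Hence $\Var g_j\le\|\Pi_j\psi\|^2$.

The logarithmic Sobolev inequality on $k$ points \cite[Theorem A.1]{DSC} states that
\[
\EE\bigl[g^2\log g^2\bigr]\le\frac{k\log(k-1)}{k-2}\,\Var g\qquad\text{whenever }\EE g^2=1 .
\]
Summing over $j$ gives $D\le k\log(k-1)/(k-2)$, and convexity extends this to mixed states. This bound is strictly less than $\log k+2\log k/(k-2)$. Since $G$ is virtually free, Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

Free measurements violate (\ref{eq:mum}), so they are not maximally strong. We need measurements that satisfy (\ref{eq:mum}) exactly and still obey an approximate form of (\ref{eq:pingpong}), with errors that do not grow with $L$.

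\section{Nested anti-commuting observables}\label{sec:nested}

\subsection{Construction}

Let $k=2^n$. Each measurement will ask $n$ binary questions in turn, and each question will depend on the earlier answers. A \emph{node} of \emph{level} $t\in[n]$ is a string $v\in\{\pm1\}^{t-1}$, which lists the answers received before the $t$-th question.

Let $W$ be the right-angled Coxeter group with one generator $s_{j,v}$ of order two for each setting $j\in[L]$ and each node $v$. The only further relations are that the following pairs commute.
\begin{itemize}
\item[(a)] $s_{j,v}$ and $s_{j,v'}$, if $v'$ is a prefix of $v$.
\item[(b)] $s_{j,v}$ and $s_{i,v'}$ with $i\ne j$, if $v$ and $v'$ have the same level.
\item[(c)] $s_{j,v}$ and $s_{i,v'}$ with $i\ne j$, where $v$ has level $t$ and $v'$ has a lower level, if $t$ is odd and $i<j$, or if $t$ is even and $i>j$.
\end{itemize}
Take $L$ pairwise anti-commuting Hermitian unitary matrices $\Gamma_1,\ldots,\Gamma_L$. Let $\cK$ be the $n$-fold tensor power of the space on which they act, and let $\Gamma_j^{(t)}$ be $\Gamma_j$ acting on the $t$-th factor. Given a unitary representation $\pi$ of $W$, define for a node $v$ of level $t$
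\[
B_{j,v}=\pi(s_{j,v})\otimes\Gamma_j^{(t)} .
\]
These are Hermitian unitaries. They commute in cases (a) and (c), and they anti-commute in case (b).

For $x\in\{\pm1\}^r$ with $0\le r\le n$, write $x_{<t}=(x_1,\ldots,x_{t-1})$ and put
\begin{equation}\label{eq:proj}
P_{j,x}=\prod_{t=1}^r\frac{1+x_tB_{j,x_{<t}}}2 .
\end{equation}
The factors commute by (a), and $P_{j,v}=P_{j,(v,1)}+P_{j,(v,-1)}$. So for each $r$ the $P_{j,x}$ form a projective measurement. We let $\cM_j$ be the one with $r=n$.

\begin{lemma}\label{lem:mum}
For every representation $\pi$, the measurements $\cM_1,\ldots,\cM_L$ satisfy (\ref{eq:mum}).
\end{lemma}
\begin{proof}
We show by induction on $t$ that $P_{i,x}P_{j,y}P_{i,x}=2^{-t}P_{i,x}$ for all $i\ne j$ and $x,y\in\{\pm1\}^t$. The case $t=0$ is trivial.

It suffices to treat one ordering of each pair $\{i,j\}$. Indeed, the identity for $(i,j)$ shows that $2^tP_{j,y}P_{i,x}P_{j,y}$ is a projector below $P_{j,y}$. The sum of these $2^t$ projectors over $x$ is $2^tP_{j,y}$, so each of them equals $P_{j,y}$.

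By (c), we can choose the ordering so that the level-$t$ observables of setting $i$ commute with all lower-level observables of setting $j$. Put $v=x_{<t}$ and $v'=y_{<t}$, so that
\[
P_{j,y}=\tfrac12P_{j,v'}+\tfrac12y_tP_{j,v'}B_{j,v'} .
\]
The operator $B_{i,v}$ anti-commutes with the second term and acts as a sign on the range of $P_{i,x}$. So this term vanishes when compressed by $P_{i,x}$. The first term is compressed to $2^{-t}P_{i,x}$, by the induction hypothesis and $P_{i,x}\le P_{i,v}$.
\end{proof}

\subsection{The uncertainty relation}

The proof of Lemma~\ref{lem:mum} needs commutation between different levels in only one of the two directions. The other direction is left free, and rule (c) alternates between the two. As a result, in the regular representation at most one setting can supply both an odd-level and an even-level first letter of a given word. This yields orthogonal projectors $\Pi_j$ (Appendix~\ref{app:words}).

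These projectors satisfy (\ref{eq:pingpong}) up to an error that is summable over the levels, uniformly in $L$ (Appendix~\ref{app:norms}). Combining that estimate with exact unbiasedness, we prove the following in Appendix~\ref{app:entropy}.

\begin{lemma}\label{lem:regular}
There are absolute constants $n_0$ and $c_1\in(0,1]$ such that, for $n\ge n_0$, $L\ge2$ and $\pi=\lambda$, every state satisfies
\[
D\le\log k-c_1(1-\pmax).
\]
\end{lemma}

Our main result follows from this.

\begin{theorem}\label{thm:main}
There are absolute constants $n_0$ and $c>0$ with the following property. For every $n\ge n_0$ and every $L\ge2$ there are projective measurements $\cM_1,\ldots,\cM_L$ with $k=2^n$ outcomes on a finite-dimensional Hilbert space such that, for all states $\rho$,
\[
\frac1L\sum_{j=1}^LH(\cM_j|\rho)\ \ge\ \Bigl(1-\frac1L\Bigr)\log k+\frac cL\,(1-\pmax).
\]
In particular (\ref{eq:max}) holds, with equality if and only if one of the measurements has a certain outcome.
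\end{theorem}
\begin{proof}
Put $\eta_1=e^{-16kL-1}$ and $\Phi=D-\log k+c_1(1-\pmax)$. By Lemmas~\ref{lem:regular} and~\ref{lem:transfer}, there is a finite-dimensional representation $\pi_N$ of $W$ in which $\Phi\le c_1\eta_1/2$ for all states. We use the measurements (\ref{eq:proj}) in this representation.

If $1-\pmax\ge\eta_1$, then $D\le\log k-(c_1/2)(1-\pmax)$. Otherwise Lemmas~\ref{lem:mum} and~\ref{lem:local} give $D\le\log k-(1-\pmax)$. So we may take $c=c_1/2$. Finally, if $\pmax=1$, then (\ref{eq:mum}) gives equality in (\ref{eq:max}).
\end{proof}

\begin{corollary}
For the same measurements and the R\'enyi entropy of any order $0\le\alpha\le1$,
\[
\min_\rho\frac1L\sum_{j=1}^LH_\alpha(\cM_j|\rho)=\Bigl(1-\frac1L\Bigr)\log k .
\]
\end{corollary}
\begin{proof}
We have $H_\alpha\ge H$ for these orders, and eigenstates attain the value.
\end{proof}

\section{Applications}

Through the argument of \citet{locking}, Theorem~\ref{thm:main} gives exactly optimal locking of a message of fixed length. Encode a uniform message $x$ under a uniform key $j\in[L]$ in the state $P_{j,x}/\Tr P_{j,x}$. By (\ref{eq:mum}), all these projectors have the same rank. A receiver who knows $j$ recovers $x$ with certainty.

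A receiver without the key applies some POVM. Given the POVM element $E$, the pair $(j,x)$ has probability $p_j(x)/L$, where $p_j$ is computed in the state $E/\Tr E$. By (\ref{eq:max}), the information gained about $(j,x)$ is at most $(\log k)/L$. No perfectly decodable encoding with $L$ equally likely keys can leak less, since guessing the key and decoding already gains this much.

\section{Open problems}

Our construction needs many levels, so it says nothing about (\ref{eq:max}) for $k=3$ or $k=4$, or for any prime $k>2$. For which $k$ does (\ref{eq:max}) have solutions for every $L$? Theorem~\ref{thm:free} shows that any obstruction has size at most $2\log k/(k-2)$ in the sum of the entropies.

The observables are explicit in the regular representation, but the passage to matrices gives no bound on the dimension. It would be interesting to know whether a number of qubits polynomial in $L$ is enough, as it is for $k=2$.

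\appendix

\section{First letters of words}\label{app:words}

Throughout the appendices $\pi=\lambda$, so the measurements act on $\ell^2(W)\otimes\cK$. We allow $\cK$ to contain an extra tensor factor on which all operators act trivially. By purification, it is then enough to consider unit vectors.

For a set $X\subseteq W$ we use the same letter for the projector onto $\ell^2(X)\otimes\cK$. All such projectors commute. The letter $C$ denotes absolute constants, which may change from line to line.

Let $|w|$ be the word length, and let $\Des(w)$ be the set of generators $s$ with $|sw|<|w|$. These are the possible first letters of $w$. We use two standard facts about right-angled Coxeter groups \cite[Chapter 4]{Davis}.
\begin{itemize}
\item[(W1)] The elements of $\Des(w)$ commute with one another.
\item[(W2)] A generator $s$ lies in exactly one of $\Des(w)$ and $\Des(sw)$. Any other generator that commutes with $s$ lies in both or in neither.
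\end{itemize}
Let $T_j(w)\subseteq[n]$ be the set of levels of the nodes $v$ with $s_{j,v}\in\Des(w)$. By (W1) and rule (c), if $i\ne j$, $t\in T_j(w)$ and $T_i(w)$ has an element below $t$, then
\begin{equation}\label{eq:order}
i<j\ \text{ for odd }t,\qquad i>j\ \text{ for even }t .
\end{equation}
Call a set of levels \emph{mixed} if it contains an odd and an even level.

\begin{lemma}\label{lem:words}
For every $w\in W$ and $t\in[n]$ the following hold.
\begin{itemize}
\item[(i)] For at most one $j$ does $T_j(w)$ contain both $t$ and a smaller level.
\item[(ii)] If $T_j(w)\setminus[t]$ is mixed, then $T_i(w)\cap[t]=\emptyset$ for all $i\ne j$.
\item[(iii)] For at most one $j$ is $T_j(w)$ mixed.
\end{itemize}
\end{lemma}
\begin{proof}
A violation of (i) or (ii) would give both $i<j$ and $i>j$ in (\ref{eq:order}).

For (iii), suppose that $T_i(w)$ and $T_j(w)$ are mixed with $i\ne j$. Let $a$ be the least element of their union, say $a\in T_i(w)$. By (ii), $T_j(w)\setminus[a]$ is not mixed, so $a\in T_j(w)$ as well. Both sets then contain a level above $a$ whose parity is opposite to that of $a$. Again (\ref{eq:order}) gives both $i<j$ and $i>j$.
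\end{proof}

Let $\Pi_j$ be the set of words $w$ for which $T_j(w)$ is mixed. By (iii), the projectors $\Pi_j$ are mutually orthogonal. We write $\Pi_j^\perp=1-\Pi_j$.

\begin{lemma}\label{lem:coset}
Let $v\in\{\pm1\}^r$, and let $\cF$ be a family of subsets of $[r]$ that is closed under taking subsets. If $T_j(w)\cap[r]\in\cF$ for all $w\in X$, then $\|P_{j,v}X\|^2\le|\cF|\,2^{-r}$. In particular,
\begin{equation}\label{eq:delta}
\|P_{j,v}\Pi_j^\perp\|^2\le3\cdot2^{-r/2}.
\end{equation}
\end{lemma}
\begin{proof}
The $r$ generators that occur in $P_{j,v}$ generate an abelian group $W_v$ of order $2^r$. Expanding (\ref{eq:proj}) gives $P_{j,v}=2^{-r}\sum_{g\in W_v}\lambda(g)\otimes U_g$ with unitaries $U_g$.

By (W2), different elements of a coset $W_vw$ have different subsets of these $r$ generators as first letters. So $X$ meets each coset in at most $|\cF|$ elements. Thus $XP_{j,v}X$ is block diagonal, and each block is a matrix of size at most $|\cF|$ whose entries are operators of norm $2^{-r}$. This proves the first claim.

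For (\ref{eq:delta}), note that at most $2^{\lceil r/2\rceil}+2^{\lfloor r/2\rfloor}\le3\cdot2^{r/2}$ subsets of $[r]$ are not mixed.
\end{proof}

\section{Norm estimates}\label{app:norms}

Let $g=(g_1,\ldots,g_L)$ be real functions on $\{\pm1\}^n$. We write $\hat g_j=\sum_xg_j(x)P_{j,x}$ and
\[
\nu(g)=\Bigl(\sum_j\EE g_j^2\Bigr)^{1/2}+\max_j\bigl(\EE g_j^8\bigr)^{1/8}.
\]
The failure of (\ref{eq:pingpong}) is measured by the operator
\[
R(g)=\sum_j\Pi_j^\perp(\hat g_j-\EE g_j)\Pi_j^\perp .
\]
For a node $v$ of level $t$ put $\varphi_j(v)=\EE[x_tg_j(x)\mid x_{<t}=v]$. Then $g_j(x)=\EE g_j+\sum_tx_t\varphi_j(x_{<t})$. Since $P_{j,(v,1)}-P_{j,(v,-1)}=B_{j,v}P_{j,v}$, we obtain $R(g)=\sum_{t=1}^nR_t(g)$, where
\[
R_t(g)=\sum_j\Pi_j^\perp\Bigl(\sum_{v\text{ of level }t}\varphi_j(v)B_{j,v}P_{j,v}\Bigr)\Pi_j^\perp .
\]
To bound this we split each generator into a part that creates a first letter and a part that removes it. The same device underlies the Khintchine inequalities for graph products of \citet{CKL}. What we need in addition is a bound that is independent of $L$ and decays with the level.

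\begin{lemma}\label{lem:key}
We have $\|R_t(g)\|\le C\sqrt t\,2^{-t/8}\nu(g)$, and hence $\|R(g)\|\le C\nu(g)$.
\end{lemma}
\begin{proof}
We treat odd $t$. For even $t$, reverse the order of the settings in what follows. Put $r=t-1$, and let $v$ range over the nodes of level $t$. Define
\[
\sigma_j^2=2^{-r}\sum_v\varphi_j(v)^2,\qquad\sigma^2=\sum_j\sigma_j^2,\qquad m=\max_{j,v}|\varphi_j(v)|,\qquad\delta=\sqrt3\,2^{-r/4}.
\]
Jensen's inequality gives $\sigma\le\nu(g)$ and $m\le2^{r/8}\nu(g)$. By (\ref{eq:delta}), $\|P_{j,v}\Pi_j^\perp\|\le\delta$.

Let $Q_{j,v}$ be the set of words with $s_{j,v}\in\Des(w)$. For fixed $j$, these projectors are mutually orthogonal by (W1). By (W2), $Q_{j,v}$ commutes with $P_{j,v}$, and $B_{j,v}=Q_{j,v}B_{j,v}+B_{j,v}Q_{j,v}$. Therefore
\[
R_t(g)=\sum_j\Pi_j^\perp(A_j+A_j^\dagger)\Pi_j^\perp,\qquad A_j=\sum_v\varphi_j(v)\,Q_{j,v}B_{j,v}P_{j,v}.
\]
Keeping only the constant term of $P_{j,v}$ gives the operator
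\[
A_j^0=2^{-r}\sum_v\varphi_j(v)\,Q_{j,v}B_{j,v}.
\]
Its summands have orthogonal ranges, so $\|A_j^0\|\le2^{-r/2}\sigma_j$.

\emph{A decomposition.}
Let $X_j$ be the set of words for which $j$ is the smallest setting with $t\in T_j(w)$. Let $Y_j$ be the set of words for which $j$ is the largest setting with $T_j(w)\cap[r]\ne\emptyset$. The $X_j$ are disjoint, and so are the $Y_j$. We claim that
\begin{equation}\label{eq:split}
A_j=X_jA_j+(1-X_j)A_jY_j+(1-X_j)A_j^0(1-Y_j).
\end{equation}

To see this, let $w\in Q_{j,v}\setminus X_j$. Then $\Des(w)$ contains a level-$t$ generator $s$ of some setting $i<j$. By rule (c), $s$ commutes with no generator of level below $t$ in a setting larger than $i$. In particular,
\begin{equation}\label{eq:empty}
T_j(w)\cap[r]=\emptyset\qquad\text{for all }w\in Q_{j,v}\setminus X_j .
\end{equation}
The operator $A_j-A_j^0$ reaches $w$ only from words $w'=s_\Lambda s_{j,v}w$. Here $s_\Lambda$ is the product of a nonempty set $\Lambda$ of generators $s_{j,v'}$ with $v'$ a proper prefix of $v$. By (\ref{eq:empty}) and (W2), $\Lambda\subseteq\Des(w')$.

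Suppose that $\Des(w')$ also contained a generator $s'$ of level below $t$ in a setting larger than $j$. By (W1), $s'$ would commute with all of $\Lambda$, so $s'\in\Des(s_{j,v}w)$ by (W2). But $s\in\Des(s_{j,v}w)$ too, by rule (b) and (W2). Since $s$ and $s'$ do not commute, this contradicts (W1). Hence $w'\in Y_j$. We have shown that $(1-X_j)(A_j-A_j^0)(1-Y_j)=0$, which is (\ref{eq:split}).

We now compress each term of (\ref{eq:split}) by $\Pi_j^\perp$ and sum over $j$. Let $\xi$ and $\zeta$ be unit vectors.

\emph{The first term.}
We have $\sum_{j,v}\|Q_{j,v}X_j\xi\|^2\le1$. So the Cauchy--Schwarz inequality gives
\begin{align*}
\Bigl|\sum_j\ip{\xi}{\Pi_j^\perp X_jA_j\Pi_j^\perp\zeta}\Bigr|
&\le\sum_{j,v}|\varphi_j(v)|\,\|P_{j,v}\Pi_j^\perp Q_{j,v}X_j\xi\|\,\|P_{j,v}\Pi_j^\perp\zeta\|\\
&\le\delta\Bigl(\sum_{j,v}\varphi_j(v)^2\|P_{j,v}\Pi_j^\perp\zeta\|^2\Bigr)^{1/2}.
\end{align*}
Write $\Pi_j^\perp\zeta=\zeta_j'+\zeta_j''$, where $\zeta_j'$ is supported on the words with $|T_j(w)\cap[r]|\le1$ and $\zeta_j''$ on the others. Lemma~\ref{lem:coset} gives $\|P_{j,v}\zeta_j'\|^2\le t2^{-r}$.

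By Lemma~\ref{lem:words}(i), each word has at most $r$ settings with $|T_j(w)\cap[r]|\ge2$. So $\sum_{j,v}\|P_{j,v}\zeta_j''\|^2=\sum_j\|\zeta_j''\|^2\le t$. The first term therefore has norm at most $\delta\sqrt{2t(\sigma^2+m^2)}$.

\emph{The second term.}
By (\ref{eq:empty}) and Lemma~\ref{lem:coset}, $\|P_{j,v}Q_{j,v}(1-X_j)\|\le2^{-r/2}$. Hence
\begin{align*}
\Bigl|\sum_j\ip{\xi}{\Pi_j^\perp(1-X_j)A_jY_j\Pi_j^\perp\zeta}\Bigr|
&\le\sum_{j,v}|\varphi_j(v)|\,2^{-r/2}\|Q_{j,v}\xi\|\,\delta\|Y_j\zeta\|\\
&\le\delta\sum_j\sigma_j\|Y_j\zeta\|\le\delta\sigma .
\end{align*}

\emph{The third term.}
Put $U_j=\Pi_j^\perp(1-X_j)$ and $U_j'=(1-Y_j)\Pi_j^\perp$. These are projectors with $\sum_j(1-U_j)\le2$ and $\sum_j(1-U_j')\le2$. We have
\[
U_jA_j^0U_j'=A_j^0-(1-U_j)A_j^0-U_jA_j^0(1-U_j').
\]
By Cauchy--Schwarz, each of the last two parts has norm at most $\sqrt2\,2^{-r/2}\sigma$ after summing over $j$.

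We take the first part together with its adjoint. The operators $A_j^0+A_j^{0\dagger}=2^{-r}\sum_v\varphi_j(v)B_{j,v}$ anti-commute for different $j$. So the square of their sum is the sum of their squares, and the sum has norm at most $2\cdot2^{-r/2}\sigma$.

Collecting all terms and their adjoints,
\[
\|R_t(g)\|\le2\delta\sqrt{2t(\sigma^2+m^2)}+2\delta\sigma+8\cdot2^{-r/2}\sigma\le C\sqrt t\,2^{-t/8}\nu(g).
\]
\end{proof}

Applying Lemma~\ref{lem:key} to $g^2=(g_1^2,\ldots,g_L^2)$ shows that every unit vector $\zeta$ satisfies
\begin{equation}\label{eq:square}
\sum_j\|\hat g_j\Pi_j^\perp\zeta\|^2\le\sum_j\EE g_j^2+C\nu(g^2).
\end{equation}
We next derive an analogue of the inequality of \citet{Voiculescu} for free sums.

\begin{lemma}\label{lem:bounded}
For all real functions $g_1,\ldots,g_L$,
\[
\Bigl\|\sum_j(\hat g_j-\EE g_j)\Bigr\|\le C\Bigl[\Bigl(\sum_j\EE g_j^2\Bigr)^{1/2}+\max_{j,x}|g_j(x)|\Bigr].
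\]
\end{lemma}
\begin{proof}
Centering the $g_j$ at most doubles the bracket. So we may assume that $\EE g_j=0$ and that the bracket equals one. Then $\nu(g)\le1$ and $\nu(g^2)\le2$. For a unit vector $\zeta$,
\[
\sum_j\ip{\zeta}{\hat g_j\zeta}=\sum_j\ip{\Pi_j\zeta}{\hat g_j\Pi_j\zeta}+2\operatorname{Re}\sum_j\ip{\Pi_j\zeta}{\hat g_j\Pi_j^\perp\zeta}+\ip{\zeta}{R(g)\zeta}.
\]
Since $\sum_j\|\Pi_j\zeta\|^2\le1$, the first sum is at most one in absolute value. The second is bounded by Cauchy--Schwarz and (\ref{eq:square}), and the last term by Lemma~\ref{lem:key}.
\end{proof}

On an eigenvector, exact unbiasedness lets us drop the supremum.

\begin{lemma}\label{lem:eigen}
Let $u$ lie in the range of $P_{i,x}$ with $x\in\{\pm1\}^n$. Let $S=\sum_{j\ne i}\hat g_j$, where $\EE g_j=0$ for all $j\ne i$. Then $\ip{u}{Su}=0$ and
\[
\|Su\|\le C\Bigl(\sum_{j\ne i}\EE g_j^2\Bigr)^{1/2}\|u\| .
\]
\end{lemma}
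\begin{proof}
The first claim follows from (\ref{eq:mum}). For the second, normalize so that $\|u\|=1$ and $\sum_{j\ne i}\EE g_j^2=1$. Let $\chi_j$ be the indicator function of $\{|g_j|>1\}$, and put $g_j'=(1-\chi_j)g_j$. All sums below run over $j\ne i$.

We have $\sum_j|\EE g_j'|=\sum_j|\EE\chi_jg_j|\le1$ and $\sum_j\EE\chi_j\le1$. So Lemma~\ref{lem:bounded} gives $\|\sum_j\hat g_j'\|\le C$ and $\|\sum_j\hat\chi_j\|\le C$. By (\ref{eq:mum}), $\|\hat g_ju\|^2=\EE g_j^2$. For a unit vector $\xi$, the remaining part of $S$ therefore satisfies
\[
\Bigl|\sum_j\ip{\xi}{\hat\chi_j\hat g_ju}\Bigr|\le\Bigl(\sum_j\ip{\xi}{\hat\chi_j\xi}\Bigr)^{1/2}\Bigl(\sum_j\EE g_j^2\Bigr)^{1/2}\le C .
\]
\end{proof}

\section{A bound for the deficit}\label{app:entropy}

We now prove Lemma~\ref{lem:regular}. We treat large and small probabilities separately, as \citet{ABBG} also do for Haar bases.

Fix a unit vector $\psi$ with outcome distributions $p_j$, and a threshold $\theta\ge1/k$. Let $\cI$ be a set of pairs $(j,x)$, called \emph{heavy}, such that $p_j(x)\ge1/k$ on $\cI$ and $p_j(x)\le\theta$ off $\cI$. The constants $C$ will not depend on $\theta$ or $\cI$. Define
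\[
f_j(x)=\begin{cases}0&\text{if }(j,x)\in\cI,\\ \max\{\log(kp_j(x)),-2\}&\text{otherwise,}\end{cases}
\]
and put $F=\sum_j\hat f_j$. Then $-2\le f_j\le\log(k\theta)$ and
\begin{equation}\label{eq:DF}
D\le\sum_{(j,x)\in\cI}p_j(x)\log\bigl(kp_j(x)\bigr)+\ip{\psi}{F\psi}.
\end{equation}

Put $V_j=-\EE f_j=\EE[kp_j-1-f_j]$ and $V=\sum_jV_j$. Pointwise we have $f_j^2+f_j^4\le C(kp_j-1-f_j)$. There are three cases to check.
\begin{itemize}
\item On a heavy pair, $f_j=0$ and $kp_j\ge1$.
\item If $f_j=\log(kp_j)$, we use $z^2+z^4\le C(e^z-1-z)$ for $z\ge-2$.
\item If $f_j=-2$, then $kp_j-1-f_j\ge1$.
\end{itemize}
Hence
\begin{equation}\label{eq:V}
0\le V_j\le2,\qquad\EE f_j^2+\EE f_j^4\le CV_j .
\end{equation}
Moreover $e^{|f_j|}\le e^2+kp_j$, so $\EE f_j^{16}\le C$. It follows that
\begin{equation}\label{eq:nu}
\nu(f)+\nu(f^2)\le C\sqrt{1+V}.
\end{equation}
We write $(V-2)_+=\max\{V-2,0\}$. Since $\sqrt{1+V}\le2+\sqrt{(V-2)_+}$, we have for all $a\ge0$
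\begin{equation}\label{eq:absorb}
a\sqrt{1+V}-(V-2)_+\le2a+a^2/4 .
\end{equation}

\begin{lemma}\label{lem:master}
Let $\zeta$ be a unit vector, and let $\xi_1,\ldots,\xi_L$ be vectors with $\sum_j\|\xi_j\|^2\le b^2$. Then
\begin{equation}\label{eq:master}
\sum_j\ip{\xi_j+\Pi_j^\perp\zeta}{\hat f_j(\xi_j+\Pi_j^\perp\zeta)}\le b^2\log(k\theta)+Cb\sqrt{1+V}-(V-2)_++\ip{\zeta}{R(f)\zeta}.
\end{equation}
In particular, $F\le\log(k\theta)+C$ as an operator.
\end{lemma}
\begin{proof}
Expand the left-hand side. The terms $\ip{\xi_j}{\hat f_j\xi_j}$ contribute at most $b^2\log(k\theta)$. The cross terms contribute at most $Cb\sqrt{1+V}$, by (\ref{eq:square}), (\ref{eq:V}) and (\ref{eq:nu}). The remaining terms add up to
\[
\ip{\zeta}{R(f)\zeta}-\sum_jV_j\|\Pi_j^\perp\zeta\|^2 .
\]
The last sum is nonnegative. It is also at least $V-2$, because $V_j\le2$ and $\sum_j\|\Pi_j\zeta\|^2\le1$. This proves (\ref{eq:master}).

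For the operator bound take $\xi_j=\Pi_j\zeta$ and $b=1$. Then use Lemma~\ref{lem:key}, (\ref{eq:nu}) and (\ref{eq:absorb}).
\end{proof}

We first consider states near an eigenstate. Unlike in Lemma~\ref{lem:local}, the neighbourhood now has a size that is independent of $k$ and $L$.

\begin{lemma}\label{lem:near}
There is an absolute constant $\eta_0\in(0,1/4]$ such that, if $k\ge1/\eta_0$ and $\eta:=1-\pmax\le\eta_0$, then $D\le\log k-\eta$.
\end{lemma}
\begin{proof}
Let $p_i(x)=1-\eta$. Put $u=P_{i,x}\psi$ and $\psi'=\psi-u$, so that $\|\psi'\|^2=\eta$. By (\ref{eq:mum}), all other outcomes of all settings have probability at most $(k^{-1/2}+\sqrt\eta)^2\le4\eta_0$. So we may take $\cI=\{(i,x)\}$ and $\theta=4\eta_0$.

Put $V'=\sum_{j\ne i}V_j$ and $S=\sum_{j\ne i}(\hat f_j+V_j)$. Since $\hat f_iu=0$, we have $Fu=-V'u+Su$. By Lemma~\ref{lem:eigen} and (\ref{eq:V}), $\ip{u}{Su}=0$ and $\|Su\|\le C\sqrt{V'}$. Using $\psi'\perp u$ and the operator bound of Lemma~\ref{lem:master},
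\begin{align*}
\ip{\psi}{F\psi}&=\ip{u}{Fu}+2\operatorname{Re}\ip{\psi'}{Fu}+\ip{\psi'}{F\psi'}\\
&\le-\tfrac34V'+C\sqrt{\eta V'}+\eta\bigl(\log(k\theta)+C\bigr)\\
&\le\eta\bigl(\log(k\theta)+C\bigr).
\end{align*}
The heavy pair contributes at most $(1-\eta)\log k$ to (\ref{eq:DF}). Hence $D\le\log k+\eta(\log(4\eta_0)+C)$. We choose $\eta_0$ so small that $\log(4\eta_0)+C\le-1$.
\end{proof}

\begin{lemma}\label{lem:far}
With $\eta_0$ as above, there is an absolute constant $n_0$ such that, if $n\ge n_0$ and $\pmax\le1-\eta_0$, then $D\le\log k-\eta_0/2$.
\end{lemma}
\begin{proof}
Let $\theta<1/e$ be a constant to be chosen at the end, and let $\cI=\{(j,x):p_j(x)>\theta\}$. We assume that $n$ is large in terms of $\theta$. We write $\varepsilon$ for any quantity whose absolute value is bounded by a function of $\theta$ and $n$ alone that decays exponentially in $n$. In particular, $\varepsilon\log k$ is again of this kind.

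\emph{The heavy part of $\psi$.}
By (\ref{eq:mum}), the product of two projectors $P_{j,x}$ belonging to distinct pairs has norm at most $k^{-1/2}$. Take any $h$ heavy pairs, with total probability $\tau$, and let $u$ be the sum of the corresponding vectors $P_{j,x}\psi$. Then $\ip{\psi}{u}=\tau$ and $\bigl|\|u\|^2-\tau\bigr|\le h^2k^{-1/2}$. Therefore
\[
\bigl|\,\|\psi-u\|^2-(1-\tau)\bigr|\le h^2k^{-1/2}.
\]
In particular $h\theta\le1+h^2k^{-1/2}$. For large $n$ this fails at $h=\lceil2/\theta\rceil$, so $|\cI|\le2/\theta$.

From now on let $u$ and $\tau$ refer to all of $\cI$, and put $\beta=\|\psi-u\|$. Then $\tau=1-\beta^2+\varepsilon$ and $\beta\le2$.

Write $u=\sum_ju_j$, where $u_j$ collects the heavy pairs of setting $j$. By (\ref{eq:delta}), $\sum_j\|\Pi_j^\perp u_j\|=\varepsilon$. Define
\[
\xi_j=\Pi_j\psi-u_j=\Pi_j(\psi-u)+\Pi_j\sum_i\Pi_i^\perp u_i-\Pi_j^\perp u_j .
\]
The second expression shows that $(\sum_j\|\xi_j\|^2)^{1/2}\le\beta+\varepsilon$. We also have $\xi_j+\Pi_j^\perp\psi=\psi-u_j$ and $\hat f_ju_j=0$. So for $\zeta=\psi$ the left-hand side of (\ref{eq:master}) equals $\ip{\psi}{F\psi}$.

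\emph{The term $R(f)$.}
Let $Z$ be the set of words $w$ such that $T_i(w)\cap(n/2,n]$ is mixed for some $i$. We apply Lemma~\ref{lem:coset} to the family of subsets of $[n]$ whose part above $n/2$ is not mixed. This gives $\|P_{j,x}(1-Z)\|^2\le3\cdot2^{-n/4}$ for all $j$ and $x$. Hence $\|(1-Z)\psi\|\le\beta+\varepsilon$.

For $t\le n/2$ we claim that $ZR_t(f)Z=0$. A nonzero matrix element of the $j$-th summand of $R_t(f)$ links two words outside $\Pi_j$. By (W2), one of them, say $w$, has $t\in T_j(w)$. If $w$ were in $Z$, the setting $i$ responsible for this would differ from $j$, because $T_j(w)$ is not mixed. This contradicts Lemma~\ref{lem:words}(ii) and proves the claim.

It follows that $|\ip{\psi}{R_t(f)\psi}|\le2(\beta+\varepsilon)\|R_t(f)\|$ for $t\le n/2$. By Lemma~\ref{lem:key}, the levels $t>n/2$ contribute at most $\varepsilon\,\nu(f)$ in total. Summing over $t$ and using (\ref{eq:nu}), we get
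\[
\ip{\psi}{R(f)\psi}\le C(\beta+\varepsilon)\sqrt{1+V}.
\]

\emph{Conclusion.}
Insert these bounds into (\ref{eq:master}). With (\ref{eq:absorb}) and $\beta\le2$ we obtain
\[
\ip{\psi}{F\psi}\le\beta^2\log(k\theta)+C\beta+\varepsilon .
\]
Every heavy probability is at most $1-\eta_0$, so the heavy pairs contribute at most $\tau(\log k-\eta_0)$ to (\ref{eq:DF}). Since $\tau=1-\beta^2+\varepsilon$,
\begin{align*}
D&\le\log k-\eta_0+C\beta-\beta^2\bigl(\log(1/\theta)-1\bigr)+\varepsilon\\
&\le\log k-\eta_0+\frac{C^2}{4(\log(1/\theta)-1)}+\varepsilon .
\end{align*}
We first fix $\theta$ so that the fraction is at most $\eta_0/4$. We then choose $n_0$ so that $\varepsilon\le\eta_0/4$ for all $n\ge n_0$. Neither choice depends on $L$ or on $\psi$.
\end{proof}

Finally, enlarge $n_0$ if necessary so that $2^{n_0}\ge1/\eta_0$. Lemmas~\ref{lem:near} and~\ref{lem:far} then cover all states, and they give Lemma~\ref{lem:regular} with $c_1=\eta_0/2$.

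\end{document}
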